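\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\HH}{\mathbb H}
\newcommand{\bH}{\mathbf H}
\newcommand{\bS}{\mathbf S}
\newcommand{\bG}{\mathbf G}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
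\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Convexity and Uniqueness of Nonlocal Liquid Drops of Arbitrary Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider sets of prescribed volume minimizing the sum of the $s$-fractional perimeter and a potential energy. For a strictly convex and coercive potential, we show that the minimizer is unique and convex, for every volume, every $s\in(0,1)$ and every dimension $N\ge2$. This answers the nonlocal form of a question of Almgren.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N\ge2$, $s\in(0,1)$ and $m>0$. This paper concerns the solutions of
\begin{equation}\label{problem}
\min\Big\{\cE(F):=P_s(F)+\int_Fg\,dx\ :\ |F|=m\Big\},\qquad
P_s(F):=\int_F\int_{F^c}\frac{dx\,dx'}{|x-x'|^{N+s}}.
\end{equation}
Here $P_s$ is the fractional perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS}, and $g:\R^N\to\R$ is convex and coercive. Sets are identified up to null sets. Cesaroni and Novaga \cite[Propositions 3.2 and 5.3]{CN} showed that minimizers exist and are bounded.

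With a local surface energy in place of $P_s$, this is the classical model for a drop or a crystal in an external field. The following question is attributed to Almgren (see \cite{Mc98}).
\begin{description}
\item[Question] Does convexity of $g$ force the minimizer to be convex and unique?
\end{description}
In the local case, McCann \cite{Mc98} and De Philippis and Goldman \cite{DG} gave a positive answer in the plane, and \cite{DG} also proves connectedness in higher dimensions. Convexity for small volumes is due to Figalli and Maggi \cite{FM}. Large volumes can be treated by the method of Caselles and Chambolle \cite{CC}. Bagagiolo, De Philippis and Goldman \cite{BDG} recently gave a new proof of this for strictly convex $g$, and they record the general case $N\ge3$ as open.

For Problem \eqref{problem}, Bessas, Novaga and Onoue \cite{BNO} proved that minimizers of sufficiently small volume are close to a ball in $C^2$, and hence convex. Their result does not need convexity of $g$. They noted that no general uniqueness result was available. Indrei \cite{Ind} formulated the nonlocal Almgren problem and proved stability estimates for radial potentials, for which the minimizers are balls. We know of no result for general convex potentials and arbitrary volumes, even on connectedness in the plane. Our main result is the following.

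\begin{theorem}\label{main}
Let $N\ge2$, $s\in(0,1)$, and let $g:\R^N\to\R$ be convex and coercive. Then Problem \eqref{problem} has a convex minimizer for every $m>0$. If $g$ is strictly convex, there is no other minimizer.
\end{theorem}

Uniqueness can fail without strict convexity, as small balls inside a region where $g$ is constant show. For potentials that are not strictly convex, we do not prove that \emph{every} minimizer is convex.

Theorem \ref{main} rests on an inequality between sets of different volumes. Let
\[
\Gamma_g(x,x'):=g(x)+g(x')-2g\Big(\frac{x+x'}2\Big)\ge0,
\]
and let $\cT_g(E,F)$ be the minimum of $\int\Gamma_g\,d\pi$ over the couplings $\pi$ of the uniform probability measures on $E$ and $F$.

\begin{theorem}\label{ineq}
Under the assumptions of Theorem \ref{main}, set $d:=N-1-s/2$. For every $m>0$ there are a convex set $E$ with $0<|E|\le m$ and a number $\Theta\ge0$ such that
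\begin{equation}\label{mainineq}
\frac{\cE(F)}{|F|}\ge\frac{\cE(E)}{|E|}+\Theta\bigg(1-\Big(\frac{|F|}{|E|}\Big)^{1/d}\bigg)+\cT_g(E,F)
\end{equation}
for all bounded sets $F$ of positive measure. Moreover, $|E|=m$ or $\Theta=0$.
\end{theorem}

If $|E|=m$, then $E$ solves \eqref{problem}. Otherwise $E$ minimizes the energy per unit volume, and for volumes above $|E|$ the constraint can be replaced by a Lagrange multiplier.

To prove Theorem \ref{ineq}, we approximate $\cE$ by a weighted semilinear energy for functions of $X\in\R^{N+1}$. We then add a variable $y$ that behaves like the radial variable of a space of dimension $k\in(0,1)$. In the enlarged space we construct a critical point such that a suitable negative power $v$ of it is a convex function of $(X,|X|^2+y^2)$. This gives $D^2v\ge(v_y/y)\,\mathrm{Id}$. The gradient of $v$ defines a vector field on the epigraph of $v(\cdot,0)$, which fails to be a calibration by the amount $(1-k)v_y/y$. The bound on the Hessian lets us absorb this defect by mass transport, and the remaining error vanishes as $k\to0$.

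Several ingredients come from earlier work. The approximation combines the extension of Caffarelli and Silvestre \cite{CS} with a phase field, in the spirit of \cite{SV}. Lemma \ref{envelope} adapts the convex envelope method of Alvarez, Lasry and Lions \cite{ALL}, with the weights used by Kennington \cite{Ken}. The penalization in Proposition \ref{existence} is modelled on \cite{ATW}. The transport argument descends from Gromov's proof of the isoperimetric inequality (see \cite{CNV,FMP}), and compositions of two gradient maps appear in \cite{Gro,ADM}. The reduction for large volumes follows the scheme of \cite{CC,BDG}, and uses a convexity property of the fractional curvature related to \cite{CNR}.

Section \ref{sec:setting} introduces the approximating problem. Section \ref{sec:construction} constructs the critical point, and Section \ref{sec:transport} proves the transport inequality. Theorem \ref{ineq} is proved in Section \ref{sec:limit}, and Theorem \ref{main} in Section \ref{sec:large}.

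\section{Notation and the Approximating Problem}\label{sec:setting}

Adding a constant, we assume $g\ge0$. We fix the exponents
\[
a:=1+s,\quad n:=N+1+a,\quad \kappa:=\tfrac{3s}4,\quad \alpha:=1+\kappa,\quad\beta:=4+2\kappa,\quad q:=2+\tfrac3\kappa=2+\tfrac4s .
\]
They satisfy $n>2\alpha$ and $n+1-\beta=d>0$.

We write $X=(x,z)\in\R^N\times\R$ and $Z=(X,y)\in\R^{N+2}$. Solutions, competitors and the test functions in weak formulations are even in $z$ and in $y$. For $k\in(0,1)$ we set
\[
d\omega:=|z|^a\,dX,\qquad d\omega_k:=\tfrac k2|y|^{k-1}d\omega\,dy,\qquad
\Delta_k:=\Delta+\frac az\partial_z+\frac{k-1}y\partial_y .
\]
The spaces $\HH$ and $\HH_k$ are the completions of the even functions in $C_c^\infty$ for the $H^1$ norms associated with $\omega$ and $\omega_k$.

By \cite{CS}, the extension $\theta_F$ of $\chi_F$ solving $\dv(|z|^{1-s}\nabla\theta_F)=0$ in $\{z\ne0\}$ satisfies
\begin{equation}\label{extension}
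\frac12\int|z|^{1-s}|\nabla\theta_F|^2dX=\int\sigma(|\xi|)\,|\widehat{\chi_F}(\xi)|^2d\xi=c_0P_s(F)
\end{equation}
for some $c_0=c_0(N,s)>0$. Here $\sigma(r)=\sigma(1)r^s$ is the minimum of $\frac12\int_\R|z|^{1-s}(|\phi'|^2+r^2|\phi|^2)\,dz$ under the condition $\phi(0)=1$.

By inf-convolution and mollification, we choose smooth, convex, globally Lipschitz functions $g_\eps\ge0$ that converge to $c_0g$ locally uniformly as $\eps\to0$, with $g_\eps\ge|x|/C-C$ uniformly in $\eps$. Let $I$ be the constant making $d\nu:=I^{-1}|z|^a(1+z^2)^{-2-s}dz$ a probability measure, and let
\[
b:=\sqrt{\eps^2+z^2},\qquad c_\eps:=s(2+s)\eps^2,\qquad\delta_\eps:=\eps^{2+s}/I .
\]
For $0\le u\in\HH\cap L^q(\omega)$ we define
\begin{gather*}
\cF(u):=\frac12\int\big(|\nabla u|^2+\eps u^2-2c_\eps u^q+c_\eps b^4u^{2q-2}\big)d\omega+\delta_\eps\int g_\eps u^q\,d\omega,\\
M(u):=\delta_\eps\int u^q\,d\omega .
\end{gather*}
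The same formulas with $\omega_k$ define $\cF_k$ and $M_k$ for functions of $Z$. The parameter $\eps\in(0,m/2)$ stays fixed until Section \ref{sec:limit}.

We use two other expressions for $\cF$. Put $\theta:=b^su$ and $\vartheta(x,z):=\theta(x,\eps z)$. Since $-(\partial_z^2+\frac az\partial_z)b^{-s}=c_\eps b^{-s-4}$, integration by parts gives
\begin{equation}\label{well}
\begin{gathered}
\cF(u)=\frac12\int b^{-2s}\big(|\nabla\theta|^2+\eps\theta^2\big)d\omega+\iint\big(c_1\eps^{-s}\mathcal W(\vartheta)+g_\eps\vartheta^q\big)dx\,d\nu,\\
M(u)=\iint\vartheta^q\,dx\,d\nu,\qquad \mathcal W(\vartheta):=\vartheta^2(1-\vartheta^{q-2})^2,
\end{gathered}
\end{equation}
with $c_1=c_1(s)>0$. In particular $\cF\ge0$ and $\cF_k\ge0$.

Next put $v:=u^{-1/\kappa}$, $\cA_u:=\{(X,t):t>v(X)\}$ and $d\mu:=t^{-\beta}d\omega\,dt$. For $\lambda\in\R$ we have
\begin{equation}\label{epi}
\cF(u)-\lambda M(u)=\kappa^2\Big(\frac12\int v^{-2\alpha}|\nabla v|^2d\omega-\int_{\cA_u}p_\lambda\,d\mu\Big),\qquad M(u)=\kappa q\delta_\eps\,\mu(\cA_u),
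\end{equation}
where
\[
\kappa\,p_\lambda(X,t):=qc_\eps+q\delta_\eps\big(\lambda-g_\eps(x)\big)-(q-1)c_\eps\frac{b^4}{t^3}-\eps t^3 .
\]
Every term of $p_\lambda$ is \emph{concave} on $\R^{N+1}\times(0,\infty)$.

For a function $p(Z,t)$ we consider the equation
\begin{equation}\label{equ}
-\Delta_ku=f_p(Z,u):=\kappa u^{q-1}p(Z,u^{-1/\kappa}).
\end{equation}
For $p=p_\lambda$ it is the Euler--Lagrange equation of $\cF_k-\lambda M_k$. In terms of $v=u^{-1/\kappa}$ it reads
\begin{equation}\label{eqv}
\cN[v]:=v^2\Delta_kv-\alpha v|\nabla v|^2=p(Z,v).
\end{equation}
A \emph{subsolution for $p$} is a nonnegative $u\in\HH_k$ with $f_p(Z,u)\in L^1_{\rm loc}(\omega_k)$ and $-\Delta_ku\le f_p(Z,u)$ weakly with respect to $\omega_k$.

The Schauder theory of $\Delta_k$ is developed in \cite{EM}. We need only the following case, with constants independent of $k$.

\begin{lemma}[Linear Estimates]\label{linear}
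Let $u\in\HH_k$ solve $u-\Delta_ku=h$ with $h\in L^2\cap L^\infty$. Then $\|u\|_{C^1}\le C\|h\|_\infty$. If $h$ is Lipschitz, then $u\in C^2$ and $\|u\|_{C^2}\le C(\|h\|_\infty+\Lip h)$. Here $C=C(N,s)$. If $h\ge0$ and $h\not\equiv0$, then $u>0$.
\end{lemma}

\begin{proof}
We have $u=\int_0^\infty e^{-t}T_th\,dt$, where $T_t$ is the product of the heat semigroup in $x$ and the Bessel semigroups of dimensions $2+s$ in $z$ and $k$ in $y$. Its kernel is positive. The last factor is given by
\[
T_th(y)=\Phi(r):=\mathbb E\,h_{\mathsf j},\qquad r=\frac{y^2}{4t},\qquad h_j:=\mathbb E\,h\big(\sqrt{4tG_{j+k/2}}\big),
\]
where $\mathsf j$ is a Poisson variable of mean $r$ and $G_\gamma$ is a Gamma variable of shape $\gamma$. Writing $G_{\gamma+1}=G_\gamma+G_1$ shows that $|h_{j+1}-h_j|\le C\sqrt{t/(j+1)}\Lip h$. Moreover,
\[
\Phi'=\mathbb E(h_{\mathsf j+1}-h_{\mathsf j})=r^{-1}\mathbb E[(\mathsf j-r)h_{\mathsf j}],\qquad r\Phi''=\mathbb E[(\mathsf j-r)(h_{\mathsf j+1}-h_{\mathsf j})].
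\]
The Cauchy--Schwarz inequality yields $|\partial_yT_th|\le C\min\{t^{-1/2}\|h\|_\infty,\Lip h\}$ and $|\partial_y^2T_th|\le Ct^{-1/2}\Lip h$. The other factors obey the same bounds. We combine them and integrate in $t$.
\end{proof}

\section{Construction of a Solution in One More Variable}\label{sec:construction}

\begin{definition}
The class $\cP$ consists of the nonnegative $u\in\HH_k$ such that $u^{-1/\kappa}=V(X,|Z|^2)$, where $V:\R^{N+1}\times\R\to[0,\infty]$ is convex, lower semicontinuous and nondecreasing in its last variable.
\end{definition}

Equivalently, $v=u^{-1/\kappa}$ is a supremum of \emph{paraboloids}
\begin{equation}\label{parab}
\ell(Z)=\tfrac c2|Z|^2+\xi\cdot X+\ell_0,\qquad c\ge0 .
\end{equation}
Thus $v$ is convex and nondecreasing in $|y|$. The class $\cP$ is closed in $\HH_k$ under almost everywhere convergence. It is invariant under multiplication by positive constants and under dilations about points $(x_0,0,0)$.

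If a paraboloid supports a function that is even in $z$, then $\xi_zz\ge0$ at the contact point. Hence, if $u\in\cP$ is positive and $C^2$, we have for $yz\neq0$
\begin{equation}\label{pinch}
D^2v\ge c_y\,\mathrm{Id},\qquad c_z\ge c_y\ge0,\qquad\text{where }c_y:=v_y/y,\quad c_z:=v_z/z .
\end{equation}

\begin{lemma}[Envelopes Are Subsolutions]\label{envelope}
Let $p(Z,t)=\mathsf p(X,|Z|^2,t)$, where $\mathsf p$ is concave, even in $z$ and nonincreasing in its second argument. Let $v\in C^2(\R^{N+2})$ solve \eqref{eqv}, with $v\ge C^{-1}\cosh(|Z|/C)$. Define
\[
v^\sharp(Z):=\min\Big\{\sum t_iv(Z_i)\ :\ t_i>0,\ \sum t_i=1,\ \sum t_iX_i=X,\ \sum t_i|Z_i|^2\ge|Z|^2\Big\}.
\]
Then $u^\sharp:=(v^\sharp)^{-\kappa}$ belongs to $\cP$ and is a subsolution for $p$.
\end{lemma}

\begin{proof}
The minimum is attained, by Carath\'eodory's theorem and the growth of $v$. We have $v^\sharp=V(X,|Z|^2)$ with $V$ finite, convex and nondecreasing in its last variable. Jensen's inequality gives $v^\sharp\ge C^{-1}\cosh(|Z|/C)$.

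Let a smooth function $\varphi$ touch $v^\sharp$ from below at a point $\bar Z$ with $\bar y\bar z\ne0$, and let $(t_i,Z_i)$ be optimal for $\bar Z$. In the local coordinates $(X,|Z|^2)$, the gradient of $\varphi$ is a subgradient of $V$. So there is a paraboloid $\ell\le v^\sharp\le v$, as in \eqref{parab}, that agrees with $\varphi$ to first order at $\bar Z$. Optimality gives $v(Z_i)=\ell(Z_i)$, and also $c=0$ if the last constraint is strict. Put $\bar v:=\ell(\bar Z)$ and $\tau_i:=v(Z_i)/\bar v$, so that $\sum t_i\tau_i=1$.

\smallskip
\textbf{STEP 1: comparison of the Laplacians.} We claim that
\begin{equation}\label{lapl}
\Delta_k(\varphi-\ell)(\bar Z)\le\sum t_i\tau_i^2\,\Delta_k(v-\ell)(Z_i).
\end{equation}
Let $\Pi(Z):=(X,|Z|^2)$ if the last constraint is an equality, and $\Pi(Z):=X$ otherwise. Then $\ell$ is an affine function of $\Pi$, and $\Pi(\bar Z)=\sum t_i\Pi(Z_i)$.

Consider the vector space of those functions $\psi=\frac\gamma2|Z|^2+\eta\cdot X+\psi_0$ that are affine in $\Pi$ and vanish at all the $Z_i$. They also vanish at $\bar Z$. Since
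\[
|\nabla\psi|^2=2\gamma\psi+|\eta|^2-2\gamma\psi_0,
\]
we have $|\nabla\psi(Z_i)|=|\nabla\psi(\bar Z)|$. Hence there are orthogonal matrices $O_i$ with $\nabla\psi(Z_i)=O_i\nabla\psi(\bar Z)$ for all such $\psi$.

Given $\zeta\in\R^{N+2}$, let $\zeta_i:=\tau_iO_i\zeta$. If $y_i=0$, we replace the last component of $\zeta_i$ by zero, which does not change $\nabla\psi(Z_i)\cdot\zeta_i$. Then $\sum t_i\nabla\psi(Z_i)\cdot\zeta_i=\nabla\psi(\bar Z)\cdot\zeta$ for all $\psi$. By duality there are numbers $\dot t_i$ with sum zero such that
\[
D\Pi(\bar Z)\zeta=\sum t_iD\Pi(Z_i)\zeta_i+\sum\dot t_i\Pi(Z_i).
\]
For small $h$, the configuration $(t_i+h\dot t_i,Z_i+h\zeta_i)$ is therefore admissible for a point $Z_h=\bar Z+h\zeta+O(h^2)$ with $\Pi(Z_h)=\sum(t_i+h\dot t_i)\Pi(Z_i+h\zeta_i)$. Thus
\[
(\varphi-\ell)(Z_h)\le\sum(t_i+h\dot t_i)(v-\ell)(Z_i+h\zeta_i).
\]
All these differences vanish, together with their gradients, at the base points. So
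\[
D^2(\varphi-\ell)(\bar Z)[\zeta,\zeta]\le\sum t_iD^2(v-\ell)(Z_i)[\zeta_i,\zeta_i].
\]
We sum over an orthonormal basis, and recall that $D^2(v-\ell)(Z_i)\ge0$. The first order terms of $\Delta_k$ vanish at the base points that lie off the axes. If $y_i=0$, the sum contains no derivative in $y$, whereas $\Delta_k$ contains the nonnegative term $k\,\partial_y^2(v-\ell)$. If $z_i=0$, then $\xi_z=0$, and $\Delta_k$ contains the additional nonnegative term $a\,\partial_z^2(v-\ell)$. This proves \eqref{lapl}.

\smallskip
\textbf{STEP 2: conclusion.} A computation gives
\[
\cN[\ell]=(n+k-2\alpha)c\,\ell^2+a\xi_z\frac{\ell^2}z+\alpha(2c\ell_0-|\xi|^2)\ell .
\]
If $\xi_z\ne0$, then $\xi_zz_i>0$ for all $i$. Since $n>2\alpha$, the right-hand side is convex in $(\ell,z)$ on the relevant range, so $\cN[\ell](\bar Z)\le\sum t_i\cN[\ell](Z_i)$. Adding $\bar v^2$ times \eqref{lapl}, we obtain
\[
\cN[\varphi](\bar Z)\le\sum t_i\,\cN[v](Z_i)=\sum t_i\,p(Z_i,v(Z_i))\le p(\bar Z,\bar v).
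\]
Thus $-\Delta_ku^\sharp\le f_p(Z,u^\sharp)$ on $\{yz\ne0\}$ in the viscosity sense, hence weakly by \cite{Ish}. The function $u^\sharp$ is locally Lipschitz, and locally $|u^\sharp_y|\le C|y|$. Cutting off at distance $\delta$ from the axes therefore produces errors $O(\delta^a+\delta^k)$, and the inequality holds on $\R^{N+2}$. Finally, $u^\sharp\in\HH_k$ by its exponential decay and the Caccioppoli inequality.
\end{proof}

\begin{lemma}[The Largest Subsolution]\label{largest}
Let $v_*\ge0$ be a maximum of finitely many paraboloids, coercive and even in $z$. Let $K\ge K_0>0$ and
\[
p:=p_\lambda+\min\{K_0(t-v_*),K(t-v_*)\}.
\]
Then there is a largest subsolution $\bar u$ for $p$. It decays exponentially and belongs to $\cP$.
\end{lemma}

\begin{proof}
There are $L$ and $R$ such that $f_p(Z,u)\le-\eps u/2$ whenever $u\ge L$ or $|Z|\ge R$. So $U:=L\min\{1,e^{-\sqrt{\eps/2}\,(|Z|-R)}\}$ is a supersolution, and testing with $(u-U)_+$ shows that every subsolution $u$ lies below $U$. The subsolutions are therefore bounded in $\HH_k$. They are also stable under maxima, so there is a largest one, $\bar u$. The method of sub- and supersolutions gives a solution between $\bar u$ and $U$, which must be $\bar u$.

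Suppose $\bar u\not\equiv0$. The coefficients of $f_p$ grow polynomially, so $|f_p(Z,\bar u)|\le C\bar u$. By Lemma \ref{linear}, applied after a dilation for the positivity, $\bar u$ is $C^2$ and positive. Lemma \ref{envelope} now provides a subsolution $\bar u^\sharp\ge\bar u$ in $\cP$. Hence $\bar u=\bar u^\sharp$.
\end{proof}

\begin{proposition}[Existence]\label{existence}
For every $k\in(0,1)$ there are $\lambda\in\R$ and a positive solution $u\in\cP\cap C^2$ of \eqref{equ} with $p=p_\lambda$, such that $|M_k(u)-m|\le\eps$. The function $u$ decays exponentially, and $\lambda$ is bounded independently of $k$.
\end{proposition}

\begin{proof}
\textbf{STEP 1: minimization in $\cP$.} We minimize $\cF_k+\Lambda(M_k-m)^2$ over $\cP\cap L^q$. Testing with a multiple of $e^{-|Z|^2}$ bounds the infimum independently of $k$ and $\Lambda$. We can thus fix $\Lambda$, independent of $k$, so that any minimizer satisfies $|M_k-m|\le\eps$.

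Along a minimizing sequence, $\int(|\nabla u|^2+u^2+b^4u^{2q-2}+|x|u^q)\,d\omega_k$ is bounded. This gives local compactness in $L^q$ and tightness of $u^q$ in $X$. Monotonicity in $|y|$ gives $\int u^2(X,y)\,d\omega\le C|y|^{-k}$. The Sobolev inequality for $\omega$ (see \cite{CR}) implies $\int u^{2+4/n}d\omega\le C\|u\|_2^{4/n}\|\nabla u\|_2^2$ on each slice, so
\[
\int_{\{|y|>R\}}u^{2+4/n}d\omega_k\le CR^{-2k/n}.
\]
Interpolation with $L^{2q-2}$ gives tightness in $y$. Hence a minimizer $u$ exists. Set $v:=u^{-1/\kappa}$, $\lambda:=2\Lambda(m-M_k(u))$ and $\cJ:=\cF_k-\lambda M_k$. Minimality says that
\begin{equation}\label{almostmin}
\cJ(u)\le\cJ(w)+\Lambda\big(M_k(w)-M_k(u)\big)^2\qquad\text{for all }w\in\cP\cap L^q .
\end{equation}

\smallskip
\textbf{STEP 2: $u$ is a subsolution.} The sublevel sets of $v$ are convex and have finite measure, so $v$ is coercive. We can therefore write $v$ as the increasing limit of functions $v_K$ as in Lemma \ref{largest}. Fix a large $K_0$, and let $\bar u_K$ be the largest subsolution for
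\[
p_K:=p_\lambda+\min\{K_0(t-v_K),K(t-v_K)\},\qquad K\ge K_0 .
\]
The functions $\bar u_K$ are bounded in $\HH_k$ and decrease to some $\bar u\in\cP$. Testing with $\bar u_K$ gives $\int\bar u_K^q(v_K-\bar u_K^{-1/\kappa})_+d\omega_k\le C/K$, so $\bar u\le u$. Passing to the limit, we see that $\bar u$ is a subsolution for $\tilde p:=p_\lambda+K_0(t-v)$. Since $\tilde p\le p_K$ on $\{t\ge v\}$, it is the largest subsolution for $\tilde p$ below $u$.

For $0\le w\le u$, the equation associated with $\tilde p$ is the Euler--Lagrange equation of
\[
\tilde\cJ(w):=\cJ(w)+\kappa^2K_0D(w),\qquad D(w):=\int_{\{u>0\}}\int_v^{w^{-1/\kappa}}(t-v)t^{-\beta}dt\,d\omega_k .
\]
Let $w$ minimize $\tilde\cJ$ under the constraint $\bar u\le w\le u$. We argue as in \cite[Theorem I.2.4]{Str}. For a test function $\psi\ge0$, put $\psi_\delta:=(\bar u-w+\delta\psi)_+$. Then $w-\delta\psi+\psi_\delta$ is admissible and $\tilde\cJ'(\bar u)\psi_\delta\le0$. Consequently
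\[
\tilde\cJ'(w)\psi\le\int_{\{\psi_\delta>0\}}\big(\nabla(w-\bar u)\cdot\nabla\psi+|f_{\tilde p}(Z,w)-f_{\tilde p}(Z,\bar u)|\,\psi\big)d\omega_k\longrightarrow0
\]
as $\delta\to0$. So $w$ is a subsolution, which forces $w=\bar u$. In particular $\tilde\cJ(\bar u)\le\cJ(u)$, and \eqref{almostmin} gives
\[
\kappa^2K_0D(\bar u)\le\Lambda\big(M_k(u)-M_k(\bar u)\big)^2 .
\]
Put $h:=\min\{1,\bar u^{-1/\kappa}/v-1\}$ on $\{u>0\}$. Then
\[
M_k(u)-M_k(\bar u)\le C\int v^{1-\beta}h\,d\omega_k,\qquad \int v^{2-\beta}h^2d\omega_k\le CD(\bar u).
\]
The function $v^{-\beta}=u^{2+4/\kappa}$ is integrable, because $u\in L^2\cap L^{2q-2}$. By the Cauchy--Schwarz inequality, $K_0D(\bar u)\le CD(\bar u)$ with $C$ independent of $K_0$. For large $K_0$ we conclude that $\bar u=u$. Thus $u$ is a bounded subsolution for $p_\lambda$, and it decays exponentially.

\smallskip
\textbf{STEP 3: $u$ is a solution.} Let $\Omega$ be the interior of the convex set $\{u>0\}$. Taking $w=(1\pm\delta)u$ in \eqref{almostmin} gives $\cJ'(u)u=0$. If $\psi$ is Lipschitz with compact support in $\Omega$, then $u\pm\delta\psi\ge0$ for small $\delta$. By Step 2, $\cJ'(u)\psi=0$. It remains to rule out a contribution from $\partial\Omega$.

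Fix $Z_0=(x_0,0,0)\in\Omega$, and let $u_r(Z):=r^Lu(Z_0+(Z-Z_0)/r)$, which lies in $\cP$. Since $v$ is convex and $\inf v>0$, we can choose $L$ so that $u_r\ge u$ for $r>1$. A change of variables shows that $\cJ(u_r)$ and $M_k(u_r)$ are differentiable in $r$. So \eqref{almostmin} gives $\cJ(u_r)-\cJ(u)=o(r-1)$.

By the exponential decay and the Caccioppoli inequality, $\|u_r-u\|_2=O(r-1)$. Also, $u_r$ is a subsolution up to an error that is $O(r-1)$ in $L^2$. Since $\partial_uf_{p_\lambda}\le C$, expanding $\cJ$ at $u_r$ gives, for $r>1$,
\[
\frac12\int|\nabla(u_r-u)|^2d\omega_k\le\cJ(u)-\cJ(u_r)+\cJ'(u_r)(u_r-u)+C\|u_r-u\|_2^2\le o(r-1).
\]
Restricting the integral to the complement of $\Omega$, we find
\[
\int_{\Omega\setminus\Omega_r}|\nabla u|^2d\omega_k=o(r-1),\qquad\Omega_r:=Z_0+(\Omega-Z_0)/r .
\]
Take a cutoff $\chi_r$ supported in $\Omega$ and equal to $1$ on $\Omega_r$, with $|\nabla\chi_r|\le C/(r-1)$. In any fixed ball, $\Omega\setminus\Omega_r$ has measure $O(r-1)$. Hence $\int\psi\nabla u\cdot\nabla\chi_r\,d\omega_k\to0$ for every test function $\psi$, and $u$ solves the equation in $\R^{N+2}$. Lemma \ref{linear} shows that $u$ is $C^2$ and positive.
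\end{proof}

\begin{lemma}[Estimates for the Solution]\label{estimates}
Let $u=v^{-\kappa}$ be given by Proposition \ref{existence}, and let $u_0:=u(\cdot,0)$.
\begin{enumerate}
\item[(i)] With $C$ independent of $k$, we have $\|u\|_{C^2}\le C$, $\ u+|\nabla u|\le Ce^{-|X|/C}$ and $\max u_0\ge1/C$.
\item[(ii)] With $C$ depending on $k$, we have $|\nabla v|^2/v+|D^2v|+c_z\le Cv^{1+\kappa/2}$.
\item[(iii)] On $\{y>0,\ z\ne0\}$, the function $v$ is smooth and $v_y>0$.
\item[(iv)] The number $A:=\cF(u_0)-\lambda M(u_0)$ equals $(1-k)\int_0^\infty\!\int y^{-1}u_y^2\,d\omega\,dy$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $f_{p_\lambda}\le-\eps u/2$ when $u$ or $|X|$ is large, uniformly in $k$. The barrier of Lemma \ref{largest}, with $|X|$ in place of $|Z|$, bounds $u$. Lemma \ref{linear} then gives the $C^2$ bound, and $u\geq0$ implies $|\nabla u|^2\le Cu$. At a maximum point, which lies on $\{y=0\}$, the equation gives $\eps\le Cu^{q-2}$.

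(ii) We have $\Delta_ku=(\eps+o(1))u$ as $|Z|\to\infty$. Comparison with radial exponentials gives $\log u=-(\sqrt\eps+o(1))|Z|$. By convexity, $|\nabla v(Z)|\le\sup_{B_1(Z)}v\le Cv(Z)^{1+\kappa/4}$. In the decomposition
\[
\Delta_kv=\tr(D^2v-c_y\mathrm{Id})+a(c_z-c_y)+(n+k)c_y
\]
all three terms are nonnegative, by \eqref{pinch}. Equation \eqref{eqv} bounds their sum.

(iii) Smoothness is standard. On $\{y>0,\ z>0\}$, the function $-u_y\ge0$ solves a linear elliptic equation and is not identically zero. So it is positive.

(iv) By the equation,
\[
\frac d{dy}\Big(\cF(u(\cdot,y))-\lambda M(u(\cdot,y))-\frac12\int u_y^2\,d\omega\Big)=\frac{k-1}y\int u_y^2\,d\omega .
\]
We integrate over $(0,\infty)$, using the decay provided by (ii).
\end{proof}

\section{The Transport Inequality}\label{sec:transport}

For nonzero functions $u,w\ge0$ of $X$, we denote by $\cT(u,w)$ the optimal transport cost, for $\Gamma_{g_\eps}$, between the normalized $x$-marginals of $u^q\omega$ and $w^q\omega$.

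We use the Brenier--McCann theorem in the following form \cite{Mc95,Mc97}. Between two absolutely continuous measures of equal finite mass, there is an essentially unique transport map that is the gradient of a convex function. The gradient of the Legendre transform is its inverse. Almost everywhere, the two Alexandrov Hessians are inverse to each other and satisfy the Jacobian equation.

\begin{theorem}[Transport Inequality]\label{transport}
Let $u_0$, $\lambda$ and $A$ be as in Lemma \ref{estimates}. Let $w\ge0$ be a nonzero Lipschitz function supported in $B_R\subset\R^{N+1}$, and let $J:=M(w)/M(u_0)$. Then
\[
\frac{\cF(w)-\lambda M(w)}J\ge\big(1+d-dJ^{1/d}\big)A+M(u_0)\,\cT(u_0,w)-C_Rk,
\]
with $C_R$ independent of $k$.
\end{theorem}

\begin{proof}
We write $p=p_\lambda$, $\cA=\cA_{u_0}$ and $W:=t^{-2\alpha}|z|^a$, so that $W\,dX\,dt=t^2d\mu$.

\smallskip
\textbf{STEP 1: a vector field on $\cA$.} Away from $\{z=0\}$, the map $(X,y)\mapsto(X,v(X,y))$ is a diffeomorphism from $\{y>0\}$ onto $\cA$. We use it to regard functions of $Z$ as functions of $(X,t)$. Let $\bG$ be its Jacobian matrix, and set
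\[
P:=\nabla v=(P_X,P_y),\qquad\bH:=D^2v,\qquad\gamma:=\alpha|P|^2/t,\qquad e:=(1-k)c_y .
\]
By \eqref{pinch}, \eqref{eqv} and Lemma \ref{estimates}(iv),
\begin{equation}\label{structure}
\bH\ge e,\qquad c_z\ge e\ge0,\qquad\tr\bH+ac_z-\gamma=\frac p{t^2}+e,\qquad A=\kappa^2\int_\cA We .
\end{equation}
The function $\phi(X,t):=-\max\{y:v(X,y)\le t\}$ is convex on $\cA$, and
\[
\nabla\phi=\frac{(P_X,-1)}{P_y},\qquad D^2\phi=\frac1{P_y}\bG^{-T}\bH\bG^{-1}>0 .
\]
The function $\Psi(\zeta):=(1+|\zeta_X|^2)/(2|\zeta_t|)$ is convex on $\{\zeta_t<0\}$ and satisfies $\partial_t\Psi\ge\frac12|\nabla_X\Psi|^2$. We set $\bz:=\nabla\Psi(\nabla\phi)=(P_X,\frac12|P|^2)$. Then
\begin{equation}\label{field}
D\bz=\bG\bH\bG^{-1},\qquad\dv(W\bz)=W(p/t^2+e).
\end{equation}

\smallskip
\textbf{STEP 2: the transport map.} The map $\nabla\phi$ is injective off $\{z=0\}$, and $\bar\mu:=(\nabla\phi)_\#(\mu|_\cA)$ is absolutely continuous. Let $\phi_w$ be a convex function whose gradient sends $\mu|_{\cA_w}$ to $J\bar\mu$. We take it even in $z$, and infinite outside $\overline{B_R}\times[0,\infty)$. The map $S:=\nabla\phi_w^*\circ\nabla\phi$ sends $J\mu|_\cA$ to $\mu|_{\cA_w}$. Almost everywhere, we define
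\[
DS:=D^2\phi_w^*(\nabla\phi)\,D^2\phi,\qquad\bS:=\bH^{1/2}\bG^{-1}DS\,\bG\bH^{-1/2},\qquad\tau:=\frac{S_t}t,\qquad\rho:=\frac{S_z}z .
\]
The formula for $D^2\phi$ shows that $\bS$ is \emph{symmetric} and positive definite. The same conjugation turns $D\bz$ into $\bH$. We have $\tau,\rho>0$, and the Jacobian equation reads
\begin{equation}\label{jac}
\rho^a\det\bS=J\tau^\beta .
\end{equation}
For $r<\beta-1=3+2\kappa$, the function $t^r$ is $\mu$-integrable on both $\cA$ and $\cA_w$. H\"older's inequality therefore gives
\begin{equation}\label{moment}
\int_\cA t^{2+\kappa/2}(t+S_t)\,d\mu<\infty .
\end{equation}

\smallskip
\textbf{STEP 3: a lower bound for the energy of $w$.} Let $\bz^w:=\nabla\Psi(\nabla\phi_w)$ and $v_w:=w^{-1/\kappa}$. The field $\bz^w$ is locally bounded in $\cA_w$, because $\phi_w$ is convex and strictly decreasing in $t$ there. The almost everywhere divergence of $W\bz^w$ is $W\mathcal D$, where
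\[
\mathcal D:=\tr\big(D^2\Psi(\nabla\phi_w)D^2\phi_w\big)+a\,\bz^w_z/z-2\alpha\,\bz^w_t/t .
\]
The first two terms are nonnegative. The last one is integrable against $W$, by \eqref{moment} and Lemma \ref{estimates}(ii). Mollifying $\phi_w$ and using Fatou's lemma, we get
\[
\int\chi W\mathcal D\le-\int W\bz^w\cdot\nabla\chi
\]
for every Lipschitz $\chi\ge0$ with compact support in $\cA_w$.

Let $\chi_1$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\chi_2:=1-\chi_1$, and take $\chi=\chi_1((t-v_w)/\delta)\chi_2(t/T)$. Since $\bz^w_X\cdot\nabla v_w-\bz^w_t\le\frac12|\nabla v_w|^2$, the right-hand side is at most
\[
\frac12\int v_w^{-2\alpha}|\nabla v_w|^2d\omega+C\int_{\cA_w\cap\{t>T\}}W\bz^w_t/t .
\]
We let $\delta\to0$ and $T\to\infty$, use \eqref{epi}, and change variables by $S$. This gives
\begin{equation}\label{lower}
\frac{\cF(w)-\lambda M(w)}J\ge\kappa^2\int_\cA W\mathcal Q,\qquad
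\mathcal Q:=\tau^2\tr(\bH\bS^{-1})+ac_z\frac{\tau^2}\rho-\gamma\tau-\frac{p(S)}{t^2}.
\end{equation}

\smallskip
\textbf{STEP 4: the linear term.} For a vector field $Y$ on $\cA$, define
\[
\cL(Y):=-\tr\big((D\bz-e)DY\big)-a(c_z-e)\frac{Y_z}z+\big(2\tr\bH+2ac_z-\gamma-\beta e\big)\frac{Y_t}t-\frac{\nabla p\cdot Y}{t^2}.
\]
Differentiating \eqref{field} gives $\dv(W\partial_j\bz)=W\big(\partial_j(p/t^2+e)-\bz\cdot\nabla\partial_j\log W\big)$. Together with \eqref{structure}, this shows that for smooth $Y$
\begin{equation}\label{null}
W\cL(Y)=-\dv\big(W(D\bz-e)Y\big)\qquad\text{on }\cA\cap\{z\ne0\}.
\end{equation}
We claim that
\begin{equation}\label{linearterm}
\kappa^2\int_\cA W\cL(S-\mathrm{id})\ge-C_Rk .
\end{equation}

First let $Y=\nabla h\circ\nabla\phi-\mathrm{id}$, where $h$ is smooth, convex and even in $\zeta_z$, and $\nabla h$ takes values in a bounded subset of $\overline{B_R}\times[0,\infty)$. By \eqref{structure} and the symmetry observed in Step 2, the contributions of $D^2h$ and of $\partial_zh/z$ to $\cL(Y)$ are nonpositive. Since $|X|\le C\log(2+t)$ on $\cA$, Lemma \ref{estimates}(ii) gives
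\begin{equation}\label{majorant}
\cL(Y)\le Ct^{\kappa/2}\big(t+\partial_th(\nabla\phi)\big),
\end{equation}
with $C$ independent of $h$. We test \eqref{null} with $\chi=\chi_1(|z|/\delta')\chi_1(y/\delta)\chi_2(t/T)$. In the coordinates $Z$,
\[
\int_\cA\chi W\cL(Y)=\int_{\{y>0\}}W\,\nabla_Z\chi\cdot(\bH-e)\big(P_yY_X,\ Y_t-P_X\cdot Y_X\big)\,dZ .
\]
We let $\delta'\to0$, then $\delta\to0$, then $T\to\infty$. The derivative of the first cutoff contributes $O(\delta'^a)$. That of the third contributes at most $C\int_{\{v>T\}}v^{-\kappa}(1+|X|)\,d\omega\,dy$, which tends to zero.

For the second cutoff we use $Y_t\ge-t$ and $|Y_X|\le R+|X|$. As $y\to0$, we have $P_y\to0$ and $0\le v_{yy}-e\to k\,v_{yy}(X,0)$, locally uniformly in $X$. Hence
\begin{align*}
\kappa^2\int_\cA W\cL(Y)&\ge-k\kappa^2\int_{\{y=0\}}v^{-2\alpha}v_{yy}\big(v+(R+|X|)|\nabla v|\big)d\omega\\
&=-k\int_{\{y=0\}}|u_{yy}|\big(\kappa u+(R+|X|)|\nabla u|\big)d\omega\ \ge\ -C_Rk,
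\end{align*}
by Lemma \ref{estimates}(i).

Now let $h_j$ be the Legendre transform of the restriction of $\phi_w$ to $\{t\le j\}$. Its mollifications are admissible, and their first two derivatives converge almost everywhere. By Fatou's lemma and \eqref{majorant}, the bound holds for $h_j$. At $\bar\mu$-almost every point we have $\partial_th_j\le\partial_t\phi_w^*$, and $h_j=\phi_w^*$ near that point for large $j$. A second use of Fatou's lemma, with \eqref{moment}, proves \eqref{linearterm}.

\smallskip
\textbf{STEP 5: the pointwise inequality.} Let $Y=S-\mathrm{id}$ and $B:=p+\nabla p\cdot Y-p(S)$. Using \eqref{structure} and $\beta=n+1-d$, we find
\begin{align*}
\mathcal Q-\cL(Y)={}&\tr\big((\bH-e)(\tau^2\bS^{-1}+\bS-2\tau)\big)+a(c_z-e)\Big(\frac{\tau^2}\rho+\rho-2\tau\Big)\\
&+e\Big[1+d+\tau^2\Big(\tr\bS^{-1}+\frac a\rho\Big)-(n+1+d)\tau\Big]+\frac B{t^2}.
\end{align*}
Both terms in the first line are nonnegative. Consider the $N+2$ eigenvalues of $\tau^2\bS^{-1}$ with weight $1$ each, the number $\tau^2/\rho$ with weight $a$, and $J^{1/d}$ with weight $d$. The total weight is $n+1+d$, and by \eqref{jac} the geometric mean is $\tau$. By the inequality of arithmetic and geometric means, the square bracket is at least $1+d-dJ^{1/d}$.

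Finally, every term of $p$ is concave, so
\[
\kappa B\ge q\delta_\eps\big(g_\eps(S_x)-g_\eps(x)-\nabla g_\eps(x)\cdot(S_x-x)\big)\ge q\delta_\eps\Gamma_{g_\eps}(x,S_x).
\]
Thus $\kappa^2\int_\cA B\,d\mu\ge M(u_0)\cT(u_0,w)$. The theorem follows from \eqref{structure}, \eqref{lower} and \eqref{linearterm}.
\end{proof}

\begin{corollary}[Removal of the Additional Variable]\label{soft}
There are a nonzero function $0\le u_\eps\in\HH$ with convex superlevel sets and a number $\Theta_\eps\ge0$ such that
\begin{equation}\label{softineq}
\frac{\cF(w)}{M(w)}\ge\frac{\cF(u_\eps)}{M(u_\eps)}+\Theta_\eps\bigg(1-\Big(\frac{M(w)}{M(u_\eps)}\Big)^{1/d}\bigg)+\cT(u_\eps,w)
\end{equation}
for every nonzero, bounded, compactly supported $w\in\HH$ with $w\ge0$. Moreover $M(u_\eps)\le m+\eps$, and either $M(u_\eps)\ge m-\eps$ or $\Theta_\eps=0$.
\end{corollary}

\begin{proof}
Write $u^k$, $v^k$ and $A_k$ for the objects of Lemma \ref{estimates}. Along a sequence $k\to0$, we have $u^k\to u^*$ in $C^1_{\rm loc}$ and $A_k\to A_*\ge0$. We set $u_\eps:=u^*(\cdot,0)\ne0$ and $\Theta_\eps:=dA_*/M(u_\eps)$. We divide the inequality of Theorem \ref{transport} by $M(u^k(\cdot,0))$ and pass to the limit using Lemma \ref{estimates}(i). This gives \eqref{softineq} for Lipschitz $w$, and the general case follows by density.

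We have
\begin{equation}\label{slices}
M_k(u^k)=\int_0^\infty ky^{k-1}M(u^k(\cdot,y))\,dy\ge y_0^k\,M(u^k(\cdot,y_0))\qquad\text{for all }y_0>0 .
\end{equation}
Letting $k\to0$ and then $y_0\to0$ gives $M(u_\eps)\le m+\eps$.

Suppose that $u^*$ depends on $y$. Then $u^*>0$ and $u^*_y<0$ at some point with $y>0$. The paraboloids supporting $v^k$ at this point converge to a paraboloid with $c>0$. So $v^k\ge|Z|^2/C-C$, uniformly for small $k$. Together with Lemma \ref{estimates}(i), this gives $M(u^k(\cdot,y))\le Cy^{-2\kappa}$. The range $y>1$ therefore contributes $O(k)$ to \eqref{slices}, and the range $y<1$ contributes at most $M(u^k(\cdot,0))$. Hence $M(u_\eps)\ge m-\eps$.

Suppose instead that $u^*$ does not depend on $y$. Since $|u^k_y|\le C\min\{1,y\}$ and $u^k$ is monotone in $y$, Lemma \ref{estimates}(iv) gives, for every $L>1$,
\[
A_k\le C\int\big(u^k(X,0)-u^k(X,L)\big)d\omega+\frac CL .
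\]
Letting $k\to0$ and then $L\to\infty$ gives $\Theta_\eps=0$.
\end{proof}

\section{Passage to the Fractional Perimeter}\label{sec:limit}

We now let $\eps\to0$. We write $\cF_\eps$ and $M_\eps$ for $\cF$ and $M$, and use the notation of \eqref{well}.

\begin{lemma}[Compactness and Lower Bound]\label{compact}
Let $u_\eps\ne0$ satisfy $\cF_\eps(u_\eps)\le CM_\eps(u_\eps)$. Along a subsequence, $\vartheta_\eps\to\chi_E(x)$ in $L^q(dx\,d\nu)$ for a set $E$ with $0<|E|<\infty$, and $c_0\cE(E)\le\liminf\cF_\eps(u_\eps)$.
\end{lemma}

\begin{proof}
For an even function $\phi$ on $\R$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{osc}
|\phi(\eps z)-\phi(\eps)|^2\le C\eps^s\big(|z|^s+|z|^{-s}\big)\int_\R|z'|^ab^{-2s}|\phi'|^2dz',
\end{equation}
and $|z|^s+|z|^{-s}$ is $\nu$-integrable. Let $\sigma_\eps(r)$ be the infimum of $\frac12\int|z|^ab^{-2s}(|\phi'|^2+r^2|\phi|^2)\,dz$ over even $\phi$ with $\int\phi(\eps z)\,d\nu=1$. It is nondecreasing in $r$. By \eqref{osc}, admissible functions of bounded energy satisfy $|\phi(z)-1|\le C|z|^{s/2}$ for $|z|\ge\eps$. Their weak limits thus equal $1$ at the origin, and $\liminf\sigma_\eps(r)\ge\sigma(r)$.

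Write $M=M_\eps(u_\eps)$, and let a bar denote the average with respect to $\nu$. The Fourier transform in $x$ gives
\begin{equation}\label{fourier}
\int\sigma_\eps(|\xi|)\,|\widehat{\bar\vartheta_\eps}|^2d\xi\le\frac12\int b^{-2s}|\nabla\theta_\eps|^2d\omega\le CM .
\end{equation}
Let $\chi_\eps$ be the characteristic function of $\{\vartheta_\eps>1/2\}$. Then $|\vartheta_\eps-\chi_\eps|^2+|\vartheta_\eps-\chi_\eps|^q\le C\mathcal W(\vartheta_\eps)$. By \eqref{well} and \eqref{osc}, the norms with respect to $dx\,d\nu$ satisfy
\[
\|\vartheta_\eps-\chi_\eps\|_2^2+\|\vartheta_\eps-\chi_\eps\|_q^q+\|\vartheta_\eps-\bar\vartheta_\eps\|_2^2\le C\eps^sM .
\]
Hence both $\|\bar\chi_\eps\|_1$ and $\|\bar\chi_\eps\|_2^2$ equal $M(1+o(1))$. The potential term gives $\int|x|\bar\chi_\eps\,dx\le CM$. So $M$ is bounded above and $\bar\chi_\eps$ is tight. Splitting the frequencies at $|\xi|=R$ gives
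\[
M(1+o(1))\le CR^NM^2+CM/\sigma_\eps(R),
\]
and choosing $R$ large bounds $M$ from below.

By \eqref{fourier} and tightness, $\bar\chi_\eps$ is precompact in $L^2$. Since $\chi_\eps-\bar\chi_\eps\to0$ in $L^2$, any limit is a characteristic function $\chi_E$, and then $\vartheta_\eps\to\chi_E$ in $L^2\cap L^q$. The lower bound follows from \eqref{fourier}, \eqref{extension} and Fatou's lemma.
\end{proof}

\begin{lemma}[Upper Bound]\label{recovery}
Let $F$ be bounded, with $|F|>0$ and $P_s(F)<\infty$. There are bounded, compactly supported functions $0\le w_\eps\in\HH$ whose associated functions $\vartheta$ converge to $\chi_F$ in $L^q(dx\,d\nu)$, and such that $\limsup\cF_\eps(w_\eps)\le c_0\cE(F)$.
\end{lemma}

\begin{proof}
Let $\theta$ be the product of $\theta_F$ with a cutoff at a large scale $R$, and put $w_\eps:=b^{-s}\theta$. Since $|z|^ab^{-2s}\le|z|^{1-s}$ and $\|\theta_F(\cdot,z)\|_2^2\le|F|$, the gradient term in \eqref{well} is at most $c_0P_s(F)+CR^{-s/2}$. As $0\le\theta\le1$, we have $\mathcal W(\theta)\le C|\theta-\chi_F|^2$. Moreover,
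\[
\|\theta(\cdot,z)-\chi_F\|_2^2\le C|z|^s\int_{\{|z'|<|z|\}}|z'|^{1-s}|\nabla\theta|^2dx\,dz' .
\]
By dominated convergence, the term containing $\mathcal W$ tends to zero. The term $\eps\theta^2$ also vanishes in the limit, and the potential term tends to $c_0\int_Fg$. We conclude by letting $R\to\infty$ slowly as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
Let $u_\eps$ and $\Theta_\eps$ be given by Corollary \ref{soft}. We first apply \eqref{softineq} to the functions of Lemma \ref{recovery} for a ball of volume $m/2$. Since $M_\eps(u_\eps)\ge m-\eps$ whenever $\Theta_\eps>0$, both $\Theta_\eps$ and $\cF_\eps(u_\eps)/M_\eps(u_\eps)$ are bounded.

Along a subsequence, $\Theta_\eps\to c_0\Theta$, and Lemma \ref{compact} provides a set $E$. It satisfies $0<|E|\le m$, and $|E|=m$ or $\Theta=0$. Along a further subsequence, $\vartheta_\eps(\cdot,z)\to\chi_E$ almost everywhere for some fixed $z$. The sets $\{\vartheta_\eps(\cdot,z)>1/2\}$ are convex, so $E$ is convex.

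Given $F$ with $P_s(F)<\infty$, we insert the functions of Lemma \ref{recovery} in \eqref{softineq}. The normalized $x$-marginals converge in $L^1$ to the uniform densities on $E$ and $F$. The costs $\Gamma_{g_\eps}\ge0$ converge to $c_0\Gamma_g$ locally uniformly. Hence $\liminf\cT(u_\eps,w_\eps)\ge c_0\cT_g(E,F)$, and \eqref{mainineq} follows.
\end{proof}

\section{The Unconstrained Problem and Proof of the Main Result}\label{sec:large}

Let $\cE_\lambda(F):=\cE(F)-\lambda|F|$, and let
\[
H_F(x):=\mathrm{P.V.}\int\frac{\chi_{F^c}(x')-\chi_F(x')}{|x-x'|^{N+s}}\,dx'
\]
be the fractional mean curvature. We recall three standard facts.
\begin{enumerate}
\item[(F1)] Intersection with a convex set does not increase $P_s$ \cite[Lemma B.1]{F2M3}. Hence $\cE_\lambda$ has minimizers, and they lie in $\{g\le\lambda\}$.
\item[(F2)] Suppose that $F$ minimizes $P_s+\int h$, that $F'$ minimizes $P_s+\int h'$, and that $h'<h$ on $F$. Then $F\subset F'$, by the submodularity of $P_s$. Likewise, $\cE_\lambda$ has a largest minimizer $F_\lambda$, and $F_\lambda=\bigcap_{\lambda'>\lambda}F_{\lambda'}$.
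\item[(F3)] A minimizer $F$ of $\cE_\lambda$ has an open representative with negligible boundary. Near a boundary point where it has a tangent ball from either side, $\partial F$ is $C^2$ and $H_F+g=\lambda$. Indeed, the blow-up there is a half-space \cite{CRS}, so the regularity results of \cite{CG,F2M3,BFV} apply (see also \cite{CN}).
\end{enumerate}

\begin{proposition}[Concavity with Respect to the Multiplier]\label{large}
Suppose that $|F_{\lambda_*}|>0$. Then, for $\lambda_*\le\lambda_0\le\lambda_1$ and $0<\tau<1$,
\begin{equation}\label{mink}
(1-\tau)F_{\lambda_0}+\tau F_{\lambda_1}\subset F_{\lambda_\tau},\qquad\lambda_\tau:=(1-\tau)\lambda_0+\tau\lambda_1 .
\end{equation}
The sets $F_\lambda$ with $\lambda\ge\lambda_*$ are convex, and their volumes cover $[|F_{\lambda_*}|,\infty)$.
\end{proposition}

\begin{proof}
Fix $\lambda'>\lambda_\tau$. Let $F'$ be the open set $F_{\lambda'}$, and let $F^i$ be the closure of $F_{\lambda_i}$. Let $L$ be a Lipschitz constant of $g$ on the $1$-neighbourhood of $\{g\le\max(\lambda',\lambda_1)\}$. Choose $\delta\in(0,1)$ with $L\delta<\lambda'-\lambda_\tau$. Applying (F2) to translates of $F^0$ gives $\dist(F^0,\R^N\setminus F')\ge\delta$.

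We claim that the sets $G_t:=(1-t)F^0+tF^1$ stay at distance more than $\delta/2$ from $\R^N\setminus F'$ for $t\in[0,\tau]$. Otherwise, by continuity, the distance equals $\delta/2$ for some $t\in(0,\tau]$. It is attained at points $x=(1-t)x_0+tx_1$ and $x'\in\partial F'$, with $x_i\in F^i$. Then $F'$ has an interior tangent ball at $x'$, and $F^i$ has an exterior tangent ball at $x_i$. So (F3) applies at these three points. Moreover,
\begin{equation}\label{touch}
(1-t)(F^0-x_0)+t(F^1-x_1)\subset\overline{F'}-x' .
\end{equation}

Let $\mu_r$ be the measure on $\R^N$ with density $(|\cdot|^2+r^2)^{-(N+s)/2}$. By Borell's theorem \cite{Bor},
\[
\mu_r\big((1-t)K_0+tK_1\big)^{-1/s}\le(1-t)\mu_r(K_0)^{-1/s}+t\mu_r(K_1)^{-1/s}
\]
for compact sets $K_0,K_1$ of positive measure. If $\partial K$ is $C^2$ near $0\in\partial K$, then $2\mu_r(K)=Cr^{-s}-H_K(0)+o(1)$ as $r\to0$, with $C=C(N,s)$. Applying these two facts to \eqref{touch}, we get
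\[
H_{F'}(x')\le(1-t)H_{F^0}(x_0)+tH_{F^1}(x_1).
\]
By (F3) and the convexity of $g$, this gives $\lambda'-g(x')\le\lambda_\tau-g(x)$. Hence $\lambda'-\lambda_\tau\le L\delta/2$, a contradiction.

Thus $G_\tau\subset F_{\lambda'}$ for all $\lambda'>\lambda_\tau$, which proves \eqref{mink}. The case $\lambda_0=\lambda_1$ gives convexity. By the Brunn--Minkowski inequality, $|F_\lambda|^{1/N}$ is concave on $[\lambda_*,\infty)$. It is right-continuous by (F2), so it is continuous. Comparison with large balls shows that $|F_\lambda|\to\infty$ as $\lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $g$ is strictly convex. Then $\Gamma_g>0$ off the diagonal, so $\cT_g(E,F)=0$ only if $E=F$. Let $E$ and $\Theta$ be given by Theorem \ref{ineq}, and let $F$ be any minimizer of \eqref{problem}. Recall that $F$ is bounded.

If $|E|=m$, then \eqref{mainineq} gives $\cE(F)\ge\cE(E)+m\cT_g(E,F)$. Therefore $F=E$.

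If $|E|<m$, then $\Theta=0$. Set $\lambda_*:=\cE(E)/|E|$. Inequality \eqref{mainineq} says that $\cE_{\lambda_*}(G)\ge|G|\,\cT_g(E,G)$ for all bounded $G$ of positive measure, while $\cE_{\lambda_*}(E)=0$. Hence $F_{\lambda_*}=E$. By Proposition \ref{large}, there is $\lambda>\lambda_*$ such that $F_\lambda$ is convex and has volume $m$. Then $F$ also minimizes $\cE_\lambda$, so $F\subset F_\lambda$. The two sets have the same volume, and thus $F=F_\lambda$.

If $g$ is only convex, consider the minimizers for the potentials $g+|x|^2/j$. They are convex and have bounded energy, so a subsequence converges in $L^1$ to a convex set of volume $m$. By lower semicontinuity and comparison with a bounded minimizer, this set solves \eqref{problem}.
\end{proof}

\begin{remark}[Limiting Problems]
The last argument applies to other limits. The potentials $g+j\dist(\cdot,\Omega)$ give a convex minimizer among the subsets of a convex body $\Omega$ with any volume $m\le|\Omega|$. Letting $s\to1$ in $(1-s)P_s+\int g$, with the lower bound of \cite{ADPM} and the pointwise convergence of \cite{Dav}, gives a convex minimizer for the Euclidean perimeter.
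\end{remark}

\end{document}
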